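\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ind}{\operatorname{ind}}

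\title{Malle's conjecture for composita of two quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The number fields of degree $16$ with Galois group $S_4\times S_4$, in its
product action, are counted by discriminant with a power saving error term.
This proves the strong form of Malle's conjecture for this group over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{M04} Malle predicted an asymptotic $cX^{1/a}(\log X)^{b-1}$ for the
number of fields with a given Galois group and discriminant at most $X$. For
quartic $S_4$-fields this is a theorem of Bhargava \cite{B05}. Wang \cite{W21}
showed how to pass from such a count to a count of composita, and with Masri,
Thorne and Tsai \cite{MTTW} she obtained the conjecture for $S_n\times A$, where
$3\le n\le5$ and $A$ is abelian. Mishra and Ray \cite{MR} allow certain
nilpotent groups in place of $A$. This article treats $S_4\times S_4$.

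In \cite{ALWW} Alberts, Lemke Oliver, Wang and Wood obtain asymptotics for many
groups which are \emph{concentrated}, meaning that the elements of least index
generate a proper subgroup. Fewer non-concentrated groups are understood. A recent example is the sextic action of $S_4$ on pairs, due to Yuan
\cite{Y26}. The group $S_4\times S_4$ is not concentrated. Bhargava's theorem
gives a lower bound of the predicted order $X^{1/4}\log X$, and the upper bound
$O(X^{1/2})$. Even the upper bound $O(X^{1/4+\eps})$ does not seem to be in the
literature.

The obstacle is ramification shared by the two factors. If two quartic fields
have the same odd squarefree absolute discriminant $d$, their tensor product has
discriminant $d^6$ rather than $d^8$. So it must be shown that quartic fields do
not cluster on the multiples of a few integers $q$, and this is needed for $q$
all the way up to the discriminant. In the earlier work on products one factor
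is nilpotent, and such fields are nearly determined by their ramified primes.
No comparable statement is known for $S_4$-fields.

\subsection{The group $S_4\times S_4$}
Fields are counted up to isomorphism. For an \'etale algebra $E$ over $\Q$,
$D_E$ is the absolute value of the discriminant of its maximal order. Over
$\Q_p$, $D_E$ is the power of $p$ which generates the discriminant ideal. For
quartic $S_4$-fields $K,L$ put
\begin{equation}\label{rho}
 \rho(K,L)=\frac{D_KD_L}{D_{K\otimes L}^{1/4}}=\prod_p\rho_p .
\end{equation}
The local factor $\rho_p$ depends only on $K\otimes\Q_p$ and $L\otimes\Q_p$. It
is at least $1$, with equality unless $p$ ramifies in both fields.

At $p\ge5$ the exponent of a discriminant is the index of a generator of
inertia, that is, the degree minus the number of cycles. If $\sigma,\sigma'\in
S_4$ have cycle lengths $m_i$ and $m_j'$, then
$\ind(\sigma,\sigma')=16-\sum_{i,j}\gcd(m_i,m'_j)$. Hence $\log_p\rho_p$ is
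given in terms of the two cycle types by the following table.
\begin{equation}\label{table}
\begin{array}{|c|cccc|}
\hline
 & 2 & 22 & 3 & 4\\
\hline
2 & 1/2 & 1 & 1/2 & 1\\
22 & 1 & 2 & 1 & 2\\
3 & 1/2 & 1 & 3/2 & 3/2\\
4 & 1 & 2 & 3/2 & 3\\
\hline
\end{array}
\end{equation}
The least positive index in $S_4\times S_4$ is $4$. It is attained on two
rational classes, so Malle's exponents are $a=4$ and $b=2$.

\begin{theorem}\label{main}
Let $N(X)$ be the number of fields of degree $16$ and absolute discriminant at
most $X$ whose Galois group is $S_4\times S_4$ in its product action. There are
constants $C_0\in\R$ and $\delta>0$ such that
\[
 N(X)=C_1X^{1/4}\log X+C_0X^{1/4}+O(X^{1/4-\delta}),
\]
where
\[
 C_1=\frac{25}{4608}\prod_p\Big(1-\frac1p\Big)^2m_p,\qquad
 m_p=\sum_{E,E'}\frac{D_{E\otimes E'}^{-1/4}}{|\Aut E|\,|\Aut E'|},
\]
and $E,E'$ run over the quartic \'etale $\Q_p$-algebras. For $p\ge5$,
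\[
 m_p=1+2p^{-1}+p^{-3/2}+7p^{-2}+3p^{-5/2}+9p^{-3}+2p^{-7/2}.
\]
\end{theorem}

Shared ramification is controlled by the next theorem. A \emph{type} is a tuple
$\tau=(q_2,q_{22},q_3,q_4)$ of positive integers whose product is squarefree and
prime to $6$. Let $N_\tau(X)$ be the number of quartic $S_4$-fields with
$D_K\le X$ in which inertia has cycle type $i$ at each prime dividing $q_i$.
Nothing is required at other primes. Put
\[
 W(\tau)=q_2^{1/4}\,q_{22}\,q_3^{3/4}\,q_4^{3/2}.
\]

\begin{theorem}\label{meansquare}
For every $\eps>0$,
\[
 \sum_\tau W(\tau)^{31/15}N_\tau(X)^2\ll_\eps X^{2+\eps}.
\]
\end{theorem}

Any exponent greater than $2$ in place of $31/15$ would suffice for Theorem
\ref{main}. The proof passes to cubic resolvents and has two parts. Section
\ref{cubic} bounds the number of cubic fields with discriminant divisible by $d$,
saving more than $d^{1/2}$ for every $d$. Section \ref{torsion} bounds the mean
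square of the $2$-torsion in their class groups. There a pair of $2$-torsion
classes is represented by two small binary quadratic forms, modulo each of which
the binary cubic form of the field is nearly a square. Square roots
linearize the congruences which tie these two conditions together, and a gap
principle then shows that two quadratic forms belong to few cubic forms. The two
parts are combined in Section \ref{summation}.

\section*{Background and notation}

The exponent $\eps>0$ is arbitrary and may change from line to line. Implied
constants may depend on it. The number of primes dividing $n$ is $\omega(n)$ and
their product is $\rad n$. The size of the $\ell$-torsion in the class group of
$F$ is $h_\ell(F)$, and $h_3(\Delta)=h_3(\Q(\sqrt\Delta))$.

For a real binary form $h$ and $t\ge1$, let $\|h\|_t$ be the largest absolute
value of a coefficient of $h(tx,y/t)$. In bounded degree
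$\|hh'\|_t\asymp\|h\|_t\|h'\|_t$, and $\SL_2$-invariants are bounded in terms of
these norms uniformly in $t$. The ring of integers of a cubic field $F$ has an
\emph{index form} $f$. This is a primitive irreducible binary cubic form with
$\Disc f=\Disc F$, whose zero scheme in $\PP^1_\Z$ is
$\operatorname{Spec}\cO_F$, see \cite{W11}. By reduction theory for $\SL_2(\Z)$,
one may choose $f$ and a power of two $t\ge1$ so that
\begin{equation}\label{reduced}
 \|f\|_t\ll D_F^{1/4},\qquad t^3\ll D_F^{1/4}.
\end{equation}
The second bound follows from the first because $f(1,0)\neq0$.

The following facts are known.

\begin{lemma}\label{cft}
\textup{(a)} A cubic field has discriminant $\Delta m^2$, with $\Delta$
fundamental or $1$. A prime $p\ge5$ divides $\Delta$ if and only if it is
partially ramified, and divides $m$ if and only if it is totally ramified. There
are $O(h_3(\Delta)m^\eps)$ cubic fields of discriminant $\Delta m^2$, and exactly
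$(h_3(\Delta)-1)/2$ of discriminant $\Delta$ \cite{H30}.

\textup{(b)} $h_3(\Delta)\ll|\Delta|^{1/3+\eps}$ \cite{EV}.

\textup{(c)} A quartic $S_4$-field $K$ with cubic resolvent $F$ has
$\Disc K=n^2\Disc F$ for an integer $n\ge1$. There are $O(h_2(F)n^\eps)$ fields
$K$ with given $F$ and $n$ \cite{Ba80}, \cite[Lemma 2.3]{Y26}.
\end{lemma}

\begin{lemma}\label{uniform}
Let $\tau$ be a type whose entries have product $q$. The number of fields
counted by $N_\tau(X)$ which have prescribed algebras $K\otimes\Q_2$ and
$K\otimes\Q_3$ is
\[
 \kappa X+O(q^{24}X^{1-1/700}),\qquad
 \kappa=\frac5{24}\prod_p\Big(1-\frac1p\Big)\sum_E\frac1{D_E|\Aut E|},
\]
where $E$ runs over the quartic \'etale $\Q_p$-algebras allowed at $p$.
\end{lemma}

\begin{proof}
This is the usual sieve, as in \cite[Proposition 4.4]{Y26}. Quartic orders with
cubic resolvents correspond to classes of pairs of integral ternary quadratic
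forms, a maximal order occurring once. Maximality at $p$ is a condition modulo
$p^2$, and the splitting type is a condition modulo $p$ \cite{B04}. The
conditions at $2$ and $3$ are open and closed, so they are defined modulo an
absolute constant $M_0$.

Two estimates of \cite{BBP} are used, in the form of \cite[Lemmas 4.1, 4.2]{Y26}.
Among the classes of absolute discriminant at most $X$ which belong to
$S_4$-fields, the number reducing into an invariant set $\Omega$ modulo $M$ is
\[
 \frac5{24}\zeta(2)^2\zeta(3)\frac{|\Omega|}{M^{12}}X+O(M^{12}X^{23/24+\eps}),
\]
and the number which are non-maximal at every prime factor of a squarefree $r$
is $O(Xr^{-2+\eps})$. Sieve over $r$ prime to $6q$. For $r\le X^{1/624}$ use the
first estimate with $M=M_0q^2r^2$, and for larger $r$ use the second, which also
bounds the omitted main terms. This gives the stated error. The value of $\kappa$
is \cite[Theorem 1.3]{B14}.
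\end{proof}

\section{Cubic fields with prescribed ramification}\label{cubic}

Throughout the rest of the article $\gamma=31/60$. In this section $d$ is
squarefree and prime to $6$, and cubic forms are written
$f=a_0x^3+a_1x^2y+a_2xy^2+a_3y^3$.

\begin{lemma}\label{cube}
For $B\ge d^{1/2}$, the number of primitive irreducible $f$ with $\|f\|_1\le B$
and $d\mid\Disc f$ is $O(B^4d^{-2/3+\eps})$.
\end{lemma}

\begin{proof}
For $r\in\prod_{p\mid d}\PP^1(\F_p)$, let $L_r$ be the lattice of forms which
vanish to order at least two at $r_p$ modulo each $p\mid d$. These
$O(d^{1+\eps})$ lattices have index $d^2$ and cover the forms to be counted. Let
$m_1\le\dots\le m_4$ be the successive minima of $L_r$, attained at
$f_1,\dots,f_4$. If exactly $j$ of them are at most $B$, then $L_r$ has
$O(B^j/(m_1\cdots m_j))$ points of norm at most $B$. Suppose that one of these points
is irreducible.

If $j=1$ there are at most two primitive forms. If $j=4$ there are $O(B^4/d^2)$
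points.

If $j=2$, then $f_1,f_2$ have no common factor, since their span contains an
irreducible form. Their Sylvester matrix has corank at least two modulo each
$p\mid d$, so their resultant is a non-zero multiple of $d^2$. Hence
$(m_1m_2)^3\gg d^2$, and there are $O(B^2d^{-2/3})$ points.

If $j=3$, consider the $\SL_2$-invariant symplectic form
$3a_0a_3'-a_1a_2'+a_2a_1'-3a_3a_0'$. Moving $r_p$ to $(1:0)$ shows that its
values on $L_r$ are divisible by $d$. It does not vanish on the span of
$f_1,f_2,f_3$, so $m_2m_3\gg d$, and there are $O(B^3/(m_1d))$ points.

A form of content $k$ lies in $O(k^{1+\eps})$ of the lattices. So $O(m^4)$ of
them have $m_1\le m$, and splitting at $m=d^{1/4}$ gives
$\sum_r1/m_1\ll d^{3/4+\eps}$. The total is
\[
 \ll d^\eps\big(d+B^2d^{1/3}+B^3d^{-1/4}+B^4d^{-1}\big)\ll B^4d^{-2/3+\eps}.
 \qedhere
\]
\end{proof}

\begin{proposition}\label{cubicprop}
The number of cubic fields of discriminant $\Delta m^2$ with $|\Delta|m^2\le Z$,
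$d\mid\Delta$ and $e\mid m$ is $O(Z^{1+\eps}d^{-\gamma}e^{-2})$.
\end{proposition}

\begin{proof}
By Lemma \ref{cft}(a) and summation over $m$, it suffices to prove
\begin{equation}\label{h3sum}
 \sum_{|\Delta|\le Y,\ d\mid\Delta}h_3(\Delta)\ll Y^{1+\eps}d^{-\gamma}
 \qquad(Y\ge d).
\end{equation}
For $Y\le d^{4/3}$ this follows from Lemma \ref{cft}(b). For larger $Y$, Lemma
\ref{cft}(a) reduces \eqref{h3sum} to the same bound for the number of cubic
fields with $D_F\le Y$ and $d\mid D_F$.

Suppose $d^{4/3}\le Y\le d^{29/15}$. By Minkowski's theorem $F$ contains a
non-zero integer of trace zero with conjugates $O(Y^{1/4})$. Its minimal
polynomial $x^3+Ax+B$ has $A\ll Y^{1/2}$, $B\ll Y^{3/4}$ and $d\mid4A^3+27B^2$.
The number of such polynomials is
\[
 \ll 2^{\omega(d)}Y^{1/2}(Y^{3/4}/d+1)\ll Y^{1+\eps}d^{-\gamma}.
\]

Suppose $Y\ge d^{29/15}$, and choose $f,t$ as in \eqref{reduced}. If
$t\le d^{1/90}$, then Lemma \ref{cube} applies with $B\asymp Y^{1/4}d^{1/30}$ and
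gives $O(Yd^{-8/15+\eps})$ fields. For a larger $t$, fix $a_0\ne0$, $a_1$ and
$a_2$. As a polynomial in $a_3$ the discriminant is quadratic, and is non-zero
modulo $p\mid d$ if $p\nmid a_0$. So $a_3$ lies in at most
$2^{\omega(d)}\gcd(a_0,d)$ classes modulo $d$. Since $a_i\ll Y^{1/4}t^{2i-3}$, the
number of forms is
\[
 \ll d^\eps\,Y^{3/4}t^{-3}\big(Y^{1/4}t^3/d+1\big)
 \ll d^\eps\big(Y/d+Y^{3/4}d^{-1/30}\big)\ll Yd^{-\gamma+\eps}.
\]
There are $O(\log 2Y)$ values of $t$, which completes the proof.
\end{proof}

\section{Pairs of $2$-torsion classes}\label{torsion}

This section proves the second ingredient.

\begin{proposition}\label{second}
Summed over cubic fields, $\sum_{D_F\le Z}h_2(F)^2\ll Z^{1+\eps}$.
\end{proposition}

For monogenized cubic fields ordered by height, the second moment was bounded by
Bhargava, Shankar and Swaminathan \cite{BSS}. The use of Minkowski's theorem to
find small representatives of $2$-torsion classes comes from \cite{BSTTTZ}. Gap
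principles were applied to class groups by Helfgott and Venkatesh \cite{HV}.
Covering the solutions of a quadratic congruence by lattices is a standard device
for conics, see \cite{HB}.

\subsection{Representation by quadratic forms}
Fix $\lambda\ge2$ and $t\ge1$ with $t^3\ll\lambda$. Write
$\|\cdot\|=\|\cdot\|_t$ and $\mu=\lambda^{2/3}$. Let $\sF$ be the set of index
forms $f$ of cubic fields with $|\Disc f|\asymp\lambda^4$ and $\|f\|\ll\lambda$.
Then $|\sF|\ll\lambda^4$. For $f\in\sF$ let $F=\Q(\theta)$ with $f(\theta,1)=0$,
and let
\[
 \Sel(f)=\{\beta\in F^\times:\beta\cO_F\text{ is the square of an ideal}\}
 /F^{\times2}.
\]
This group maps onto the $2$-torsion of the class group. The substitutions
$x\mapsto x+ky$ with $|k|\le t^2$ change $\|\cdot\|$ by a bounded factor. So a
field with $D_F\asymp\lambda^4$ satisfying \eqref{reduced} has at least $t^2$
forms in $\sF$. By dyadic summation, Proposition \ref{second} follows from
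\begin{equation}\label{goal}
 \sum_{f\in\sF}|\Sel(f)|^2\ll t^2\lambda^{4+\eps}.
\end{equation}

Let $\fJ=\cO_F+\theta\cO_F$. This ideal has norm $|f(1,0)|^{-1}$ and represents
the restriction of $\cO(1)$ to $\{f=0\}$. An integral form $h$ of degree $n$
defines the integral ideal $[h]=h(\theta,1)\fJ^{-n}$. Its valuations are the
intersection multiplicities of $f$ and $h$ on $\PP^1_\Z$. Since $\cO(-1)$ has no
cohomology on $\PP^1_\Z$,
\begin{equation}\label{J2}
 h\mapsto h(\theta,1)\ \text{ is a bijection from integral quadratic forms onto }
 \fJ^2.
\end{equation}

Normalize the complex zeros $\xi_j=(x_j,y_j)$ of $f$, compatibly with complex
conjugation, so that $(x_j/t,ty_j)$ is a unit vector. Since
$|\Disc f|\asymp\|f\|^4$, the directions of these three unit vectors are
uniformly separated. So for every real quadratic form $h$,
\begin{equation}\label{values}
 \|h\|\asymp\max_j|h(\xi_j)|.
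\end{equation}
Factoring $f(tx,y/t)$ also gives $|f(1,0)|\asymp\lambda|y_1y_2y_3|$.

For $s\in\Sel(f)$ let $\nu(s)$ be the least norm of an integral quadratic form
$h$ with $h(\theta,1)\in s$.

\begin{lemma}\label{minkowski}
For every $s\in\Sel(f)$, $\nu(s)\ll\mu$.
\end{lemma}

\begin{proof}
Take $\beta\in s$, with $\beta\cO_F=I^2$. By \eqref{J2}, each non-zero
$z\in\fJ I^{-1}$ gives a form $h$ with $h(\theta,1)=\beta z^2$. Here $h(\xi_j)$
is $y_j^2$ times the $j$th conjugate of $\beta z^2$. By Minkowski's theorem $z$
can be chosen with
\[
 \max_j|h(\xi_j)|^3\ll|y_1y_2y_3|^2\,|N\beta|\,N(\fJ I^{-1})^2D_F
 =\frac{|y_1y_2y_3|^2D_F}{f(1,0)^2}\asymp\lambda^2.\qedhere
\]
\end{proof}

\begin{definition}
A \emph{datum} $\bg=(c_1,c_2,g_1,g_2)$ consists of squarefree positive integers
$c_i$ and non-proportional primitive quadratic forms $g_i$, with discriminants
$d_i\ne0$ and norms $n_i=\|g_i\|$, such that $c_in_i\ll\mu$. Let $\sS(\bg)$ be
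the set of $f\in\sF$ for which the classes $s_i$ of $c_ig_i(\theta,1)$ lie in
$\Sel(f)$ and satisfy
\begin{equation}\label{third}
 \nu(s_1s_2)\ge\max(c_1n_1,c_2n_2).
\end{equation}
\end{definition}

Note that $1\le|d_i|\ll n_i^2$. Write $c_0=\gcd(c_1,c_2)$ and $c=c_1c_2/c_0^2$.

For given $f$, at least $|\Sel(f)|^2-6|\Sel(f)|$ triples $(s_1,s_2,s_3)$ have
product $1$ and no entry equal to $\pm1$. In at least a third of them $\nu(s_3)$
is largest. For such a triple, write forms attaining $\nu(s_1)$ and $\nu(s_2)$ as
$c_ig_i$ with $g_i$ primitive. By minimality $c_i$ is squarefree. Taking norms
shows that the only classes in $\Sel(f)$ containing a rational number are
$\pm1$. So $d_i\ne0$, and $g_1,g_2$ are not proportional. With Lemma
\ref{minkowski} this gives
\begin{equation}\label{reduction}
 \sum_{f\in\sF}|\Sel(f)|^2\ll\lambda^4+\sum_\bg|\sS(\bg)|.
\end{equation}

\subsection{The gap principle}
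Call a cubic form $u$ \emph{bounded} at a prime $p\ge5$ if its coefficients are
$p$-adic integers, at $p=2,3$ if they have absolute value $O(1)$, and at
$\infty$ if $\|u\|\ll\lambda$. The implied constants are absolute.

\begin{definition}
Forms $f,f'\in\sS(\bg)$ are \emph{linked} if there is a rational cubic form $u$,
bounded at every place, such that $g_1g_2$ divides $u^2-ff'$. A subset of
$\sS(\bg)$ is \emph{linked} if any two of its members are.
\end{definition}

\begin{lemma}\label{gap}
A linked subset of $\sS(\bg)$ has
$O\big(\lambda^3c_0^{-3/2}c^{-5/4}(n_1n_2)^{-9/4}\big)$ elements.
\end{lemma}

\begin{proof}
Fix a member $f$ and work in its field. For each member $f'$ choose $u$ as in the
definition. Then $u$ determines $f'$, because $f$ is prime to $g_1g_2$ and
$\deg f'<4$. Let $C$ be a positive integer, bounded absolutely, such that all the
forms $Cu$ are integral.

Put $G=cg_1g_2$. Then $G(\theta,1)\in s_1s_2$, so $[G]=\fa^2$ with $\fa$
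integral. Let $\fb$ be the ideal whose valuations are half those of $[g_1g_2]$,
rounded up. By Gauss's lemma $C^2(u^2-ff')/(g_1g_2)$ is integral, and hence
$Cu(\theta,1)\in\fb\fJ^3$. The valuations of $\fa$ and $\fb$ agree away from $c$.
At a prime over $p\mid c$ of ramification index $e$, that of $\fa$ is larger by
$\lfloor e/2\rfloor$. So $\fa$ has index at most $c$ in $\fb$. At the cost of a
factor $c$, assume that all the numbers $Cu(\theta,1)$ lie in one coset of
$\fa\fJ^3$.

Attach to $u$ the point
\[
 z(u)=\big(u(\xi_j)\,|G(\xi_j)|^{-1/2}\big)_{j=1,2,3},
\]
which lies in a fixed real vector space of dimension three. The quadratic form
$(u^2-ff')/G$ has norm $O(\lambda^2/(cn_1n_2))$ and takes the value
$u(\xi_j)^2/G(\xi_j)$ at $\xi_j$. Therefore
\[
 |z(u)|^2\ll\frac{\lambda^2}{cn_1n_2}.
\]
Suppose $z(u)\ne z(u')$. Then $C^2(u-u')(\theta,1)^2/G(\theta,1)$ is a non-zero
element of $\fJ^2$ in the class $s_1s_2$. By \eqref{J2}, \eqref{values} and
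\eqref{third},
\[
 |z(u)-z(u')|^2\gg\nu(s_1s_2)\ge(c_0^2cn_1n_2)^{1/2}.
\]
The ratio of the upper bound to this lower bound is $\gg1$, since $c_in_i\ll\mu$.
Comparing volumes, the number of distinct points $z(u)$ is
\[
 \ll\lambda^3(cn_1n_2)^{-3/2}(c_0^2cn_1n_2)^{-3/4}.
\]
Finally, if $z(u)=z(u')$ then $C(u-u')$ is an integer multiple of $f$. Since
$\|f\|\asymp\lambda$, this leaves $O(1)$ choices of $u'$.
\end{proof}

\subsection{Square roots}\label{roots}
It remains to cover $\sS(\bg)$ by few linked sets. Let $A_i$ be the coordinate
ring of $\{g_i=0\}\subset\PP^1_\Q$, a quadratic field or $\Q\times\Q$. For
$f,f'\in\sS(\bg)$ the ratio $f/f'$ is a unit of $A_i$.

\begin{lemma}\label{squares}
For $f\in\sS(\bg)$, the intersection multiplicities of $f$ and $g_i$ above any
$p\nmid c_i$ are even. The set $\sS(\bg)$ is a union of $O(\lambda^\eps)$ sets,
in each of which all ratios $f/f'$ are squares in $A_1$ and in $A_2$.
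\end{lemma}

\begin{proof}
The first claim holds because $[c_ig_i]$ is a square. If also $p\nmid d_i$, then
$\{g_i=0\}$ is \'etale over $\Z_p$, so $f/f'$ has even valuation at the primes of
$A_i$ over $p$. By genus theory, the elements of $A_i^\times$ with even valuation
away from $c_id_i$ fall into $2^{O(1+\omega(c_id_i))}$ square classes.
\end{proof}

The following local conventions are used in the next two subsections. Let $g$ be
the product of the distinct primitive irreducible factors of $g_1g_2$. At a prime
$p$, change variables by an element of $\SL_2(\Z_p)$. At $\infty$, substitute
$(tx,y/t)$, rotate, and divide all cubic forms by $\lambda$. This can be done so
that the leading coefficient of $g$ is comparable to its largest coefficient.
Write $h(x)$ for $h(x,1)$ in these coordinates. The roots $r_j$ of $g(x)$ are then
$O(1)$, and a cubic form is bounded when its coefficients are $O(1)$. For $p\ge5$
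the leading coefficient of $g$ can be made a unit, and \emph{the implied constants
in inequalities between $p$-adic absolute values are taken to be $1$}. Divided
differences are written $h[r_j,r_k]$, $h[r_j,r_k,r_l]$, and so on.

Let $f\in\sS(\bg)$ and let $l_j$ be square roots of the values $f(r_j)$. Then
$|l_j|\ll1$ and $|l_j-l_k|\,|l_j+l_k|\ll|r_j-r_k|$. For $j<k$ put
$\alpha_{jk}=\max(|l_j-l_k|,|r_j-r_k|)$, rounded up to a power of two at
$\infty$. Thus $|r_j-r_k|\le\alpha_{jk}\ll1$ and
\begin{equation}\label{linear}
 |l_j|\ll1,\qquad|l_j-l_k|\ll\alpha_{jk},\qquad
 |l_j+l_k|\ll|r_j-r_k|/\alpha_{jk}.
\end{equation}
At a prime $p$, each $\alpha_{jk}$ has $O(1+v_p(\Disc g))$ possible values, and
only one if $p\nmid6\Disc g$. At $\infty$ it has $O(\log\lambda)$, because
$|\Disc g|\ge1$ forces $|r_j-r_k|\gg\lambda^{-O(1)}$. So the array of all the
$\alpha_{jk}$, at all places, has $O(\lambda^\eps)$ possible values.

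\subsection{The case of coprime forms}

\begin{lemma}\label{coprime}
If $g_1$ and $g_2$ have no common factor, then $\sS(\bg)$ is a union of
\[
 O\big(\lambda^\eps n_1^2n_2^2/\rad(d_1d_2)\big)
\]
linked sets.
\end{lemma}

\begin{proof}
Restrict to one of the sets of Lemma \ref{squares}, and fix a member $f_0$. For
$w,w'\in A=A_1\times A_2$, let $U(w,w')$ be the unique cubic form whose
restriction to $\{g=0\}$ is $f_0ww'$. The map $U$ is symmetric and bilinear, and
each member of the set is $U(w,w)$ for some $w\in A$. Since $g$ divides
$U(w,w')^2-U(w,w)U(w',w')$, it suffices to sort these $w$ into classes on which
$U(w,w')$ is bounded at every place.

At each place let $r_1,r_2$ be the roots of $g_1$, and $r_3,r_4$ those of $g_2$.
Put $l_j(w)=w(r_j)\sqrt{f_0(r_j)}$. At a cost of $O(\lambda^\eps)$, fix the array
$\alpha_{jk}$. The conditions \eqref{linear} then confine $w$ to a set $\Lambda$,
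which is a lattice in $A\otimes\Q_p$ or a symmetric convex body in $A\otimes\R$.
Let $w,w'\in\Lambda$ and $u=U(w,w')$, so that $u(r_j)=l_jl_j'$. The identity
\[
 2(l_jl_j'-l_kl_k')=(l_j-l_k)(l_j'+l_k')+(l_j+l_k)(l_j'-l_k')
\]
shows that all values and first divided differences of $u$ at the roots are
$O(1)$. Hence, for $k=3,4$,
\begin{equation}\label{divided}
 |u[r_1,r_2,r_k]|\ll\frac1{|r_1-r_2|},\qquad
 |u[r_1,r_2,r_3,r_4]|\ll H:=\frac1{|r_1-r_2|\,|r_3-r_4|}.
\end{equation}
By Newton's interpolation formula, the coefficients of $u$ are $O(H)$.

\emph{The real place.} Here $H\asymp n_1n_2|d_1d_2|^{-1/2}$. Cover $\Lambda$ by
$O(H^2)$ translates of $H^{-1/2}\Lambda$. If $w,w'$ come from $f,f'$ and lie in
one translate, then
\[
 2U(w,w')=f+f'-U(w-w',w-w')
\]
is bounded.

\emph{The finite places.} Let $v=v_p(d_1d_2)$, so that $H\asymp p^{v/2}$. If
$v=0$, no subdivision is needed. It will be shown that $O(p^{v-1})$ classes
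suffice when $v\ge1$. This proves the lemma, since
\[
 \frac{n_1^2n_2^2}{|d_1d_2|}\prod_{p^v\|d_1d_2}p^{v-1}
 =\frac{n_1^2n_2^2}{\rad(d_1d_2)}.
\]

Let $s\ge0$ be least such that $p^sU$ is integral on $\Lambda\times\Lambda$. Then
$s\le v/2$ for $p\ge5$, and $s\le v/2+O(1)$ for $p=2,3$. One may assume $s\ge1$.
Put $m=\lceil s/2\rceil$, and sort the $w$ by their orbits under $\Z_p^\times$ in
$\Lambda/p^m\Lambda$. If $w'=\eta w+z$ with $\eta$ a unit and $z\in p^m\Lambda$,
then
\[
 2\eta\,U(w,w')=\eta^2f+f'-U(z,z)
\]
is integral. There are $O(p^{3m})$ orbits, which is enough for $p=2,3$.

Let $p\ge5$. Each $w$ under consideration is a zero modulo $p$ of the quadratic
map $p^sU(w,w)$, which does not vanish identically modulo $p$. So $w$ has
$O(p^3)$ possible residues, and $O(p^{3m-1})$ orbits of primitive vectors occur.
The imprimitive vectors form $O(p^{3m-3})$ orbits. Since $3m\le v$ unless $v=2$,
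only the case $v=2$, $s=1$ remains.

In this case three of the roots have the same residue. Otherwise every divided
difference of order at least two could be formed with unit denominators, and $s$
would be $0$. It is claimed that $u=U(w,w')$ is integral as soon as its leading
coefficient $u[r_1,r_2,r_3,r_4]$ is integral, and that the bilinear form
$p\,u[r_1,r_2,r_3,r_4]$ on $\Lambda/p\Lambda$ is degenerate. The zeros of a
degenerate quadratic form on $\F_p^4$ are covered by $O(p)$ totally isotropic
subspaces, so this claim supplies the required $O(p)$ classes. Up to symmetry
there are two cases.

Suppose $v_p(d_1)=2$ and $v_p(d_2)=0$. One may assume that $r_1,r_2,r_3$ have the
same residue. Then $r_4$ has a different residue and lies in $\Z_p$. So
$u[r_1,r_2,r_4]$ is integral, and Newton's formula gives the first assertion.
There is a primitive $w\in\Lambda$ with $l_1(w)=l_2(w)=l_3(w)=0$. For this $w$ and
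any $w'$, the leading coefficient $u(r_4)/\prod_{j\le3}(r_4-r_j)$ is integral. This
gives the second assertion.

Suppose $v_p(d_1)=v_p(d_2)=1$. After a translation, all the roots have absolute
value $p^{-1/2}$. If the leading coefficient of $u$ is integral, then by
\eqref{divided} all its coefficients have absolute value at most $p^{1/2}$, and so
are integral. Multiplication by $x$ on $A\otimes\Q_p=\Q_p[x]/(g)$ multiplies $l_j$
by $r_j$. It preserves $\Lambda$, because $|r_j-r_k|\le\alpha_{jk}\le1$. Also
$x\Lambda\not\subset p\Lambda$, because $|r_j/p|>1$. The leading coefficient of
$U(xw,w')$ is
\[
 r_4\,u[r_1,r_2,r_3,r_4]+u[r_1,r_2,r_3].
\]
It has absolute value at most $p^{1/2}$, so it is integral. Thus the non-zero
image of $x\Lambda$ in $\Lambda/p\Lambda$ lies in the radical.
\end{proof}

\begin{lemma}\label{sumcoprime}
The data with $g_1,g_2$ coprime contribute $O(t^2\lambda^{4+\eps})$ to
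\eqref{reduction}.
\end{lemma}

\begin{proof}
Place $n_1,n_2$ in dyadic ranges. A form $g_i$ has coefficients of sizes
$O(n_it^{-2})$, $O(n_i)$ and $O(n_it^2)$. Fix $d_i$. If both outer coefficients
are non-zero, the middle one determines them up to $O(\lambda^\eps)$ choices. If
one of them is zero, the middle one is determined up to sign. So there are
$O(\lambda^\eps n_i)$ forms with $g_i(1,0)\ne0$, and $O(t^2n_i)$ with $g_i(1,0)=0$.
The second possibility occurs for at most one $i$. Hence there are
$O(\lambda^\eps t^2n_1n_2)$ pairs with given $d_1,d_2$.

By Rankin's method $\sum_{n\le M}1/\rad n\ll M^\eps$, so
$\sum_{d_1,d_2}1/\rad(d_1d_2)\ll\lambda^\eps$. The sum of $c_0^{-3/2}c^{-5/4}$ over
$c_1,c_2$ converges. Lemmas \ref{gap} and \ref{coprime} now bound the
contribution by
\[
 \lambda^{3+\eps}t^2(n_1n_2)^{3-9/4}\ll\lambda^{3+\eps}t^2\mu^{3/2}
 =t^2\lambda^{4+\eps}.\qedhere
\]
\end{proof}

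\subsection{The case of a common factor}
Now let $g_i=\ell_0\ell_i$, where $\ell_0,\ell_1,\ell_2$ are pairwise independent
primitive linear forms. Put $b_i=\det(\ell_0,\ell_i)$, so that $d_i=b_i^2$. Let
$a(f)\ne0$ be the value of $f$ at a fixed primitive integral zero of $\ell_0$.
Write $(b,n^\infty)$ for the largest divisor of $b$ composed of primes dividing
$n$.

\begin{lemma}\label{common}
The set of $f\in\sS(\bg)$ with $a(f)=a$ is a union of
\[
 O\Big(\lambda^\eps\,\frac{n_1n_2}{|b_1b_2|}\,(b_1b_2,(6a)^\infty)\Big)
\]
linked sets.
\end{lemma}

\begin{proof}
By Lemma \ref{squares} one may fix a member $f_0$ and assume that $f/f_0=w_i^2$ at
the zero of $\ell_i$, for $i=1,2$, where $w\in\Q^2$. For $z\in\Q^2$ let $h_z$ be
the cubic form which is divisible by $\ell_0^2$ and equals $z_i^2f_0$ at the zero
of $\ell_i$. For two members $f,f'$ put
\[
 u=\tfrac12(f+f'-h_{w-w'}).
\]
Then $u=w_iw_i'f_0$ at the zero of $\ell_i$. Since $\ell_0$ divides $f-f'$, also
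$u^2-ff'\equiv\frac14(f-f')^2\equiv0\pmod{\ell_0^2}$. So $g_1g_2$ divides
$u^2-ff'$, and $f,f'$ are linked if $h_{w-w'}$ is bounded at every place.

At each place, translate the coordinates of Section \ref{roots} so that the root of
$\ell_0$ is $r_0=0$. The roots of $\ell_1,\ell_2$ satisfy $|r_i|\asymp|b_i|$ at
finite places, and $|r_i|\asymp|b_i|/n_i$ at $\infty$. Put
$l_i(w)=w_i\sqrt{f_0(r_i)}$ and $l_0=\sqrt{f_0(0)}$. The number $l_0$ is a square
root of $f(0)$ for every member $f$. Fix the array $\alpha_{jk}$. Subtracting the
inequalities \eqref{linear} for $w$ and $w'$ shows that $z=w-w'$ lies in the
two-dimensional lattice or convex body $\Lambda$ defined by
\[
 |l_i(z)|^2\ll|r_i|,\qquad|l_1(z)-l_2(z)|\ll\alpha_{12},\qquad
 |l_1(z)+l_2(z)|\ll|r_1-r_2|/\alpha_{12}.
\]
For $z\in\Lambda$ one has $h_z(r_i)=l_i(z)^2$, so the first divided differences of
$h_z$ at the nodes $0,r_1,0,r_2$ are $O(1)$. As in \eqref{divided}, the
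coefficients of $h_z$ are $O(H)$, where now $H=|r_1r_2|^{-1}$.

At $\infty$, the vectors $w$ lie in one translate of $\Lambda$. Covering it by
translates of $H^{-1/2}\Lambda$ gives $O(H)=O(n_1n_2/|b_1b_2|)$ classes.

At $p\mid6a$ put $\beta_i=v_p(r_i)$, and suppose $\beta_1\le\beta_2$. Then
$O(p^{\beta_1+\beta_2})$ classes suffice. If $\beta_1=\beta_2$, use the cosets of
$p^{\beta_1}\Lambda$. If $\beta_1<\beta_2$, then $|r_1-r_2|=|r_1|$, so the linear
polynomial $h_z(x)/x^2$ has bounded coefficients once
$v_p(l_i(z))\ge\beta_i+\beta_1/2$ for $i=1,2$. On $\Lambda$ one already has
$|l_i(z)|\ll p^{-\beta_i/2}$. So these two conditions define a sublattice of index
$O(p^{\beta_1+\lceil(\beta_1+\beta_2)/2\rceil})=O(p^{\beta_1+\beta_2})$.

At $p\nmid6a$, nothing is needed unless $p\mid b_1b_2$, and then four classes
suffice. Indeed $f(x)$ has a square root $\phi_f\in l_0(1+x\Z_p[[x]])$, and
$l_i(w)=\pm\phi_f(r_i)$ whenever $|r_i|<1$. Fix these signs. The series
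$\psi=(\phi_f-\phi_{f'})/x$ has integral coefficients, and
$h_z(r_i)/r_i^2=\psi(r_i)^2$ when $|r_i|<1$. So $h_z(x)/x^2$ has integral values at
$r_1$ and $r_2$. Its divided difference is integral too, since either
$|r_1-r_2|=1$ or both values are given by $\psi^2$.
\end{proof}

\begin{lemma}\label{sumcommon}
The data in which $g_1,g_2$ have a common factor contribute
$O(t^2\lambda^{4+\eps})$ to \eqref{reduction}.
\end{lemma}

\begin{proof}
Fix $c_1,c_2,\ell_0$ and dyadic ranges for $n_1,n_2$. Put $n_0=\|\ell_0\|$, so that
$\|\ell_i\|\asymp n_i/n_0$. If $\sS(\bg)$ is not empty, then
\begin{equation}\label{n0}
 n_0\ge1/t,\qquad n_0^2\ll n_1n_2,\qquad n_0^2\ll\mu.
\end{equation}
The first bound holds for any non-zero integral linear form, and the second
follows from $\det(\ell_1,\ell_2)\ne0$. For the third, the form
$c_1c_2\ell_1\ell_2$ represents $s_1s_2$. So \eqref{third} gives
$c_1n_1\ll c_1c_2n_1n_2/n_0^2$, whence $n_0^2\ll c_2n_2\ll\mu$.

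The integer $a=a(f)$ is $O(\lambda n_0^3)$. By Lemma \ref{squares} its squarefree
part divides both $c_1b_1$ and $c_2b_2$, and so is $O((c_1c_2n_1n_2)^{1/2})$. Thus
$a$ lies in a set, independent of $\ell_1$ and $\ell_2$, of size
\[
 \ll(\lambda n_0^3)^{1/2}(c_1c_2n_1n_2)^{1/4}.
\]
Given $b_i$, the form $\ell_i$ is determined modulo $\Z\ell_0$, so it has
$O(1+n_i/n_0^2)$ possible values. For each $a$,
\[
 \sum_{0<|b|\ll n_i}\frac{(b,(6a)^\infty)}{|b|}\ll\lambda^\eps,
\]
because $O(\lambda^\eps)$ integers of size $O(\lambda)$ divide a power of $6a$.
Lemmas \ref{gap} and \ref{common} therefore bound the sum over $\ell_1,\ell_2$ by
\[
 \frac{\lambda^{7/2+\eps}}{c_0c}\,n_0^{3/2}
 \Big(\frac1{n_1}+\frac1{n_0^2}\Big)\Big(\frac1{n_2}+\frac1{n_0^2}\Big).
\]
The sum of $1/(c_0c)$ over $c_1,c_2\ll\mu$ is $O(\lambda^\eps)$.

There are $O(1+n^2)$ primitive linear forms of norm at most $n$. When $n_0\ge1$,
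the product of the two brackets is $O(n_0^{-2})$ by \eqref{n0}. These $\ell_0$
contribute $O(\lambda^{7/2+\eps}\mu^{3/4})=O(\lambda^{4+\eps})$. The $O(1)$ forms
with $n_0<1$ contribute $O(\lambda^{7/2+\eps}t^{5/2})=O(t^2\lambda^{11/3+\eps})$.
\end{proof}

Lemmas \ref{sumcoprime} and \ref{sumcommon} prove \eqref{goal}, and with it
Proposition \ref{second}.

\section{Summation}\label{summation}

\begin{proof}[Proof of Theorem \ref{meansquare}]
For coprime squarefree $d,e$ prime to $6$, let $M(d,e;Z)$ be the sum of $h_2(F)$
over the cubic fields counted in Proposition \ref{cubicprop}. By that proposition
and Cauchy--Schwarz,
\[
 d^\gamma e^2M(d,e;Z)^2\ll Z^{1+\eps}\sum_{D_F\le Z,\ de\mid D_F}h_2(F)^2.
\]
Each field occurs for $O(Z^\eps)$ pairs $d,e$. So Proposition \ref{second} gives
\begin{equation}\label{Msum}
 \sum_{d,e}d^\gamma e^2M(d,e;Z)^2\ll Z^{2+\eps}.
\end{equation}

Let $K$ be counted by $N_\tau(X)$, with cubic resolvent $F$ and $D_K=n^2D_F$. Under
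$S_4\to S_3$ the cycle types $2$ and $4$ map to transpositions, type $3$ to
$3$-cycles, and type $22$ to the identity. Hence the primes of $q_2q_4$ are
partially ramified in $F$, those of $q_3$ are totally ramified, and comparing
discriminants gives $q_{22}q_4\mid n$. By Lemma \ref{cft}(c) and Cauchy--Schwarz,
\[
 N_\tau(X)^2\ll X^\eps\sum_{m\le X}m\,
 M\Big(q_2q_4,\,q_3;\,\frac X{(q_{22}q_4m)^2}\Big)^2.
\]
Since $31/15=4\gamma$ and $5\gamma\le3$,
\[
 W(\tau)^{31/15}\le(q_2q_4)^\gamma\,q_3^2\,(q_{22}q_4)^3.
\]
Summing over $q_2$ and $q_3$ by \eqref{Msum} leaves
\[
 X^{2+\eps}\sum_{q_{22},q_4,m\le X}\frac1{q_{22}q_4m^3}\ll X^{2+\eps}.\qedhere
\]
\end{proof}

A \emph{pattern} $\pi$ consists of a pair of quartic \'etale algebras over $\Q_2$,
a pair over $\Q_3$, and two types $\tau,\tau'$ whose entries have the same product
$q=q(\pi)$. Let $P_\pi(Z)$ be the number of ordered pairs $(K,L)$ of quartic
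$S_4$-fields which satisfy these local conditions and have $D_KD_L\le Z$. The
pattern determines $\rho_p$ for $p\mid6q$. For $e\mid q$ put
$\rho(\pi,e)=\prod_{p\mid6e}\rho_p$, and put $\rho(\pi)=\rho(\pi,q)$. Table
\eqref{table} shows that
\begin{equation}\label{rhoW}
 q^{1/2}\le\rho(\pi)\ll W(\tau)W(\tau').
\end{equation}
In particular $O(R^3)$ patterns have $\rho(\pi)\le R$.

\begin{lemma}\label{patterns}
For $R,Z\ge1$,
\begin{equation}\label{tail}
 \sum_{\rho(\pi)\ge R}P_\pi(Z)\ll R^{-31/30}Z^{1+\eps}.
\end{equation}
Let $\kappa_\pi$ be the product of the two densities attached to $\pi$ by Lemma
\ref{uniform}. There are real numbers $\beta_\pi$ such that
\begin{gather}
 P_\pi(Z)=\kappa_\pi Z\log Z+\beta_\pi Z+O(q^{48}Z^{1-1/1400}),\label{hyperbola}\\
 \sum_{R\le\rho(\pi)<2R}(\kappa_\pi+|\beta_\pi|)\ll R^{-31/30+\eps}.\label{coeffs}
\end{gather}
\end{lemma}

\begin{proof}
Cover the region $D_KD_L\le Z$ by $O(\log2Z)$ boxes $D_K\le X_1$, $D_L\le X_2$ with
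$X_1X_2\le2Z$. Only $q\le Z$ can occur, and $4^{\omega(q)}$ types have product $q$.
By \eqref{rhoW}, Cauchy--Schwarz and Theorem \ref{meansquare},
\[
 \sum_\pi\rho(\pi)^{31/30}N_\tau(X_1)N_{\tau'}(X_2)\ll Z^{1+\eps},
\]
which proves \eqref{tail}. Formula \eqref{hyperbola} follows from Lemma
\ref{uniform} by the hyperbola method, splitting at $Z^{1/2}$.

For \eqref{coeffs}, apply \eqref{hyperbola} at $Z=(2R)^B$ and at $Z^2$, where $B$ is
a large absolute constant. Solving the two equations gives
\[
 \kappa_\pi+|\beta_\pi|\ll P_\pi(Z)/Z+P_\pi(Z^2)/Z^2+R^{-5}
\]
whenever $\rho(\pi)<2R$. Now sum over $\pi$, using \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every non-trivial Galois subfield of the normal closure of a quartic $S_4$-field
contains its quadratic resolvent. So $K\otimes L$ is a field with group
$S_4\times S_4$ exactly when $K$ and $L$ have different quadratic resolvents. Every
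field counted by $N(X)$ arises in this way, and $K,L$ are its only quartic
subfields. Put $Y=X^{1/4}$, and let $T(Y)$ be the number of all ordered pairs of
quartic $S_4$-fields with
\[
 D_KD_L\le\rho(K,L)\,Y.
\]
By \eqref{rho}, $2N(X)$ is the number of these pairs which have different quadratic
resolvents.

M\"obius inversion over the common ramified primes $p\ge5$ gives
\begin{equation}\label{mobius}
 T(Y)=\sum_\pi\sum_{e\mid q(\pi)}(-1)^{\omega(q(\pi)/e)}P_\pi\big(\rho(\pi,e)Y\big).
\end{equation}
Fix a small $\eta>0$. Apply \eqref{tail} in dyadic ranges, using
$2^{\omega(q)}\ll\rho(\pi)^\eps$. This shows that \eqref{mobius} converges
absolutely, and that the patterns with $\rho(\pi)>Y^\eta$ contribute
$O(Y^{1-\eta/30+\eps})$. The same bound holds for the number of pairs counted by
$T(Y)$ with $\rho(K,L)>Y^\eta$.

For the other $O(Y^{3\eta})$ patterns insert \eqref{hyperbola}. The errors total
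$O(Y^{1-1/1400+101\eta})$. By \eqref{coeffs} the main terms may then be summed over
all patterns, with a further error $O(Y^{1-\eta/30+\eps})$. If $\eta$ is small
enough, it follows that
\[
 T(Y)=C_1'Y\log Y+C_0'Y+O(Y^{1-\delta'})
\]
for some $C_0'$ and some $\delta'>0$, where
\[
 C_1'=\sum_\pi\kappa_\pi\,\rho_2\rho_3\prod_{p\mid q(\pi)}(\rho_p-1)
 =\Big(\frac5{24}\Big)^2\prod_p\Big(1-\frac1p\Big)^2
 \sum_{E,E'}\frac{\rho_p(E,E')}{D_ED_{E'}|\Aut E|\,|\Aut E'|}.
\]
The inner sum is $m_p$, by the definition of $\rho_p$. For $p\ge5$, the algebras
with a given cycle type of inertia have $\sum1/|\Aut E|=1$. So $m_p$ is the sum of
$p^{-\ind(\sigma,\sigma')/4}$ over the $25$ pairs of cycle types, which is the
stated expression.

It remains to remove the pairs with equal quadratic resolvents. For fixed $\Delta$,
Lemma \ref{cft}(a),(b) gives $O(Z^{1/2+\eps})$ cubic fields with
$D_F=|\Delta|m^2\le Z$. By Proposition \ref{second} and Cauchy--Schwarz, the sum of
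$h_2(F)$ over them is $O(Z^{3/4+\eps})$. By Lemma \ref{cft}(c), there are then
$O(Z^{3/4+\eps})$ quartic $S_4$-fields with $D_K\le Z$ and a given quadratic
resolvent, uniformly in $\Delta$. Summing over the field of smaller discriminant,
$O(Z^{7/8+\eps})$ pairs have equal resolvents and $D_KD_L\le Z$. The pairs with
$\rho(K,L)>Y^\eta$ were bounded above, and for the rest one may take $Z=Y^{1+\eta}$.
So $2N(X)$ differs from $T(X^{1/4})$ by a power saving error. The theorem follows,
with $C_1=C_1'/8$ and $C_0=C_0'/2$.
\end{proof}

\end{document}
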